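\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\NN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Quadratic Klein-Gordon equation]{Scattering up to the ground state for the quadratic Klein-Gordon equation in dimensions three to five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dichotomy between scattering and blow-up below the ground state for the quadratic Klein-Gordon equation in 3D, 4D and 5D, for energy data without symmetry. At the ground state energy, the only further possibility is convergence to the ground state. The main case is 3D, where the equation is mass-subcritical and we recover a positive virial functional by a normal form correction.
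\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We consider real-valued solutions of
\begin{equation}\label{main}
\partial_t^2u-\Delta u+u=u^2,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1)\in\HH:=H^1(\R^d)\times L^2(\R^d),
\end{equation}
where $d=3,4,5$. The energy and the momentum
\[
E(u,u_t)=\int\frac12\big(u_t^2+|\nabla u|^2+u^2\big)-\frac13u^3\,dx,\qquad P(u,u_t)=\int u_t\nabla u\,dx
\]
are conserved. The ground state $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^2$, which exists only for $d\le5$. Write $\vec u=(u,u_t)$ and let $S(t)$ be the free Klein-Gordon group. We say that $u$ \emph{scatters} as $t\to\pm\infty$ if $S(-t)\vec u(t)$ converges in $\HH$.

Let us first recall what is known for the focusing power $|u|^pu$. Payne and Sattinger \cite{PS} divided the solutions below the ground state energy into global ones and ones that blow up. Scattering of the global solutions was proved by Ibrahim, Masmoudi and Nakanishi \cite{IMN} for $p>4/d$, up to the energy-critical power. The mass-critical power $p=4/d$ is treated in \cite{KSV} for $d=2$ and in \cite{CGM} for $d\ge3$. For the 3D cubic equation, Nakanishi and Schlag \cite{NS} described the dynamics at and slightly above the ground state energy. These results use the positivity of the virial functional in the potential well, which fails for $p<4/d$.

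The nonlinearity $u^2$ has the size of the power $p=1$, but it is non-resonant. Small, smooth and localized solutions in 3D scatter by the work of Klainerman \cite{Kl} and Shatah \cite{Sh}, and Schottdorf \cite{Sc} proved scattering for small data in the energy space. For large data, Guo and Shen \cite{GS} proved scattering below the ground state for radial solutions in 4D. They left the 3D case open because it is mass-subcritical, and we are not aware of a later solution.

Our first theorem settles the 3D case and removes the radial assumption. Throughout, $q=4$ if $d=3$, and $q=3$ if $d=4,5$.

\begin{thm}\label{thm-below}
Let $d\in\{3,4,5\}$, $(u_0,u_1)\in\HH$ and $E(u_0,u_1)<E(Q,0)$.
\begin{enumerate}
\item[(a)] If $\|u_0\|_{H^1}>\|Q\|_{H^1}$, the solution of \eqref{main} blows up in finite time in both time directions.
\item[(b)] If $\|u_0\|_{H^1}<\|Q\|_{H^1}$, the solution is global, belongs to $L^q(\R^{1+d})$, and scatters as $t\to\pm\infty$.
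\end{enumerate}
For $d=3,4$, the same holds with the $H^1$ norms in (a) and (b) replaced by $L^2$ norms.
\end{thm}

\begin{rem}
(a) The energy bound is optimal, since $Q$ neither scatters nor blows up. Equality of the two norms is impossible below the ground state.

(b) Part (a) and the global existence in part (b) are known \cite{PS,GS}. The new assertion is scattering. In 4D and 5D it follows from the usual virial functional, once the arguments of Sections \ref{sec-small} and \ref{sec-large} are available.
\end{rem}

The second theorem covers the endpoint.

\begin{thm}\label{thm-at}
Let $d\in\{3,4,5\}$, $(u_0,u_1)\in\HH$ and $E(u_0,u_1)=E(Q,0)$. In each time direction, either $\vec u(t)\to(Q(\cdot-y),0)$ in $\HH$ for some $y\in\R^d$, or else:
\begin{enumerate}
\item[(a)] $u$ blows up in finite time, if $\|u_0\|_{H^1}>\|Q\|_{H^1}$;
\item[(b)] $u$ is global and scatters, if $\|u_0\|_{H^1}\le\|Q\|_{H^1}$.
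\end{enumerate}
\end{thm}

\begin{rem}
(a) The virial functional of \eqref{main} is
\[
K(u)=\int|\nabla u|^2-\frac d6u^3\,dx.
\]
In 3D it is negative on some arbitrarily small functions. However, a small solution changes sign every half period, so $\int u^3$ should cancel in time. We construct an explicit functional $\Psi$, of the type arising in Shatah's normal form \cite{Sh}, such that $K+\frac d{dt}\Psi\ge0$ on the \emph{whole} potential well (Proposition \ref{positive}). The estimate is not perturbative, and sharp constants are essential. For small perturbations of a kink, virial estimates adapted to quadratic terms were used in \cite{KMM}.

(b) The reduction to a compact solution of zero momentum follows Kenig and Merle \cite{KM}, as adapted to Klein-Gordon equations in \cite{IMN,KSV}. We replace the profile decomposition by weak asymptotic states, an idea of Tao \cite{T}. The threshold argument is modelled on \cite{DM,DR}, and the modulation splitting in Section \ref{sec-small} is a Lorentz invariant variant of the one in \cite{Sc}.

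(c) We use $d\ge3$ through the integrability of $t^{-d/2}$. We make no claim for $d=2$.
\end{rem}

\medskip
\noindent{\bf Notations}

$\bullet$ $\jb{\cdot,\cdot}$ is the $L^2$ pairing, $\jb\xi=(1+|\xi|^2)^{1/2}$, and $P_{\le k}$ is a smooth projection to $|\xi|\lesssim2^k$.

$\bullet$ $\HH^{1/2}=H^{1/2}\times H^{-1/2}$. The group $S(t)$ is unitary on $\HH$ and on $\HH^{1/2}$.

$\bullet$ $E_Q=E(Q,0)$, $\QQ=\{(Q(\cdot-y),0):y\in\R^d\}$ and $\delta(\vec u)=\operatorname{dist}_\HH(\vec u,\QQ)$.

$\bullet$ Terminating decimals in formulas are exact rational numbers.

\section{Perturbed Strichartz estimates and small data scattering}\label{sec-small}

In this section $L^r=L^r(\R^{1+d})$, and $\Phi=1+|\xi|^2-\tau^2$ is the symbol of $\Box+1$. We need two classical estimates.

\begin{lem}[\cite{St}, {\cite[Theorem 2.3]{KRS}}]\label{classical}
Let $\frac{2(d+2)}d\le r\le\frac{2(d+1)}{d-1}$. Solutions of $(\Box+1)u=F$ satisfy
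\[
\|u\|_{L^r}+\|\vec u\|_{L^\infty_t\HH^{1/2}}\lesssim\|\vec u(0)\|_{\HH^{1/2}}+\|F\|_{L^{r'}},
\]
and the Fourier multipliers $(\Phi\pm i)^{-1}$ are bounded from $L^{r'}$ to $L^r$.
\end{lem}

The exponent $q$ lies in this range. We also use the standard local theory (see \cite{GV}): \eqref{main} is locally well-posed in $\HH$ for a time depending on the norm of the data, with persistence of regularity and finite speed of propagation. On a bounded interval $I$, uniqueness holds in $L^q(I\times\R^d)\supset L^\infty(I;H^1)$. For $d=4,5$ this follows from Lemma \ref{classical}. For $d=3$ such a solution lies in $C(I;\HH^{1/2})$, and one applies Gronwall's inequality with $H^{1/2}\cdot H^{1/2}\subset H^{-1/2}$.

Let $\Sigma=\{|\Phi|\le\frac12\}$. Denote by $L^r_\Sigma$ the functions in $L^r$ with Fourier support in $\Sigma$, and by $L^2_{\rm far}$ the orthogonal complement of $L^2_\Sigma$. With $1/q+1/\tilde q=1/2$, define the Banach spaces
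\[
Z=L^q_\Sigma+(L^4_\Sigma\cap L^{\tilde q}_\Sigma)+(L^2\cap L^q),\qquad N=L^{q'}+L^2_{\rm far}.
\]
Let $Z_T$ be the space of restrictions to $t\ge T$, with the quotient norm.

\begin{lem}[Quadratic term]\label{product}
$\|uu'\|_N\lesssim\|u\|_Z\|u'\|_Z$.
\end{lem}
\begin{proof}
Points of $\Sigma$ are timelike, with Minkowski length between $\sqrt{1/2}$ and $\sqrt{3/2}$. The sum of two of them has $\tau^2-|\xi|^2\ge2$ if they lie on the same sheet. Otherwise it has $\tau^2-|\xi|^2\le(\sqrt{3/2}-\sqrt{1/2})^2<\frac13$. Hence $|\Phi|\ge\frac23$ on the closure of $\Sigma+\Sigma$, and
\[
L^q_\Sigma\cdot L^{\tilde q}_\Sigma\subset L^2_{\rm far},\qquad L^4_\Sigma\cdot L^4_\Sigma\subset L^2_{\rm far}.
\]
The remaining products lie in $L^{q'}$, because $L^2\cdot L^{\tilde q}\subset L^{q'}$ and, when $q=3$, $L^q\cdot L^q\subset L^{q'}$.
\end{proof}

\begin{lem}[Duhamel term]\label{duhamel}
Let $F\in N$, and let $u=I_TF$ solve $(\Box+1)u=F$ with $\vec u(T)=0$. Then
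\[
\|u\|_Z+\|u\|_{L^q}+\|\vec u\|_{L^\infty_t\HH^{1/2}}\lesssim\|F\|_N,
\]
and $S(-t)\vec u(t)$ converges in $\HH^{1/2}$ as $t\to\infty$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the multiplier $1_{\Sigma^c}/\Phi$. Since $\jb\Phi^{-2}$ is a linear combination of $(\Phi\pm i)^{-1}$, Lemma \ref{classical} and duality show that $\jb\Phi^{-1}$ maps $L^{q'}\to L^2$ and $L^2\to L^q$. As $|\Lambda|\lesssim\jb\Phi^{-1}$ and $|\Lambda-(\Phi+i)^{-1}|\lesssim\jb\Phi^{-2}$, it follows that $\Lambda$ maps $L^{q'}+L^2$ to $L^2\cap L^q$.

If $F\in L^{q'}$, then $u-\Lambda F\in L^q_\Sigma$, and the assertions follow from Lemma \ref{classical}. Suppose that $F\in L^2_{\rm far}$. Outside $\Sigma$ we have $||\tau|-\jb\xi|\gtrsim\jb\xi^{-1}$, so
\[
\int_{|\Phi|>1/2}\frac{\jb\xi^2+\tau^2}{\Phi^2}\,d\tau\lesssim\jb\xi.
\]
By Cauchy-Schwarz in $\tau$ and the Riemann-Lebesgue lemma, $(\Lambda F,\partial_t\Lambda F)$ is bounded in $\HH^{1/2}$ by $C\|F\|_{L^2}$ and tends to zero as $|t|\to\infty$. The difference $u-\Lambda F$ is a free wave, and Lemma \ref{classical} applies to it.
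\end{proof}

\begin{lem}[Free waves]\label{free}
Let $\phi$ be a free wave with data in $\HH$. Then $\|\phi\|_Z\lesssim\|\vec\phi\|_{\HH^{1/2}}$, and $\|\phi\|_{Z_T}\to0$ as $T\to\infty$. Moreover, for some $c=c(d)\in(0,1)$ and all $k\ge0$,
\begin{equation}\label{weak-small}
\|\phi\|_Z\lesssim2^{-k/2}\|\vec\phi\|_\HH+C_k\|\vec\phi\|_\HH^{1-c}\|P_{\le k}\phi\|_{L^\infty}^c.
\end{equation}
\end{lem}
\begin{proof}
The first bound is the estimate in $L^q_\Sigma$. For \eqref{weak-small}, apply it to the high frequencies. Estimate $P_{\le k}\phi$ in $L^4_\Sigma\cap L^{\tilde q}_\Sigma$ by interpolating between $L^{2(d+2)/d}$ and $L^\infty$.

For the limit, we may assume by density that $\phi$ has bounded spatial frequency. Choose $\zeta$ with $\zeta(-\infty)=0$ and $\zeta(\infty)=1$, such that $\zeta'$ is a Schwartz function with Fourier support in a sufficiently small interval around $0$. Then $\zeta(t-T/2)\phi$ belongs to $L^q_\Sigma$ and tends to zero there. The function $1_{t\ge T}(1-\zeta(t-T/2))\phi$ tends to zero in $L^2\cap L^q$. The sum of the two equals $\phi$ for $t\ge T$.
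\end{proof}

\begin{prop}\label{small}
There is $\eta_0>0$ with the following property. Let $\vec u\in C([T,\infty);\HH)$ solve \eqref{main}, and let $\phi$ be the free wave with $\vec\phi(T)=\vec u(T)$. If $\|\phi\|_{Z_T}\le\eta_0$, then $u\in L^q([T,\infty)\times\R^d)$ and $u$ scatters as $t\to\infty$.
\end{prop}
\begin{proof}
By Lemmas \ref{product} and \ref{duhamel}, the map $u\mapsto\phi+I_T(u^2)$ is a contraction on the ball of radius $2\eta_0$ in $Z_T$. The fixed point lies in $L^q$, so it is our solution, and $S(-t)\vec u(t)$ converges in $\HH^{1/2}$.

Put $\nabla_yu=u(\cdot+y)-u$. The same lemmas, applied to
\[
(\Box+1)\nabla_yu=(u+u(\cdot+y))\nabla_yu,
\]
give $\sup_{t\ge T}\|\nabla_y\vec u(t)\|_{\HH^{1/2}}\lesssim\|\nabla_y\vec u(T)\|_{\HH^{1/2}}$. Since
\[
\|\vec\psi\|_\HH^2\sim\|\vec\psi\|_{\HH^{1/2}}^2+\int\|\nabla_y\vec\psi\|_{\HH^{1/2}}^2\frac{dy}{|y|^{d+1}},
\]
dominated convergence shows that $S(-t)\vec u(t)$ converges in $\HH$.
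\end{proof}

\section{Variational analysis and the corrected virial estimate}\label{sec-var}

We recall that $\|Q\|_3^3=\|Q\|_{H^1}^2=6E_Q$ and $\|\nabla Q\|_2^2=\frac d6\|Q\|_{H^1}^2$. The sharp Gagliardo-Nirenberg inequality \cite{W,Kw} reads
\begin{equation}\label{GN}
\frac{\|u\|_3^3}{\|Q\|_3^3}\le\Big(\frac{\|u\|_2}{\|Q\|_2}\Big)^{\frac{6-d}2}\Big(\frac{\|\nabla u\|_2}{\|\nabla Q\|_2}\Big)^{\frac d2}\le\Big(\frac{\|u\|_{H^1}}{\|Q\|_{H^1}}\Big)^3.
\end{equation}
The two ends are equal only for multiples of translates of $Q$. Also, the kernel of $L=-\Delta+1-2Q$ is spanned by the $\partial_jQ$; see \cite{Kw,CGNT}.

For $(u,v)\in\HH$, let $\alpha$, $\beta$, $\gamma$ be the quantities $\|u\|_{H^1}^2$, $\int u^3$, $\|v\|_2^2$, each divided by $\|Q\|_{H^1}^2$. Then
\begin{equation}\label{abc}
E/E_Q=3\gamma+3\alpha-2\beta,\qquad|\beta|\le\alpha^{3/2}.
\end{equation}
In particular $E\ge\frac16\|(u,v)\|_\HH^2$ when $\alpha\le1$. If $E\le E_Q$, then
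\begin{equation}\label{cone}
2\beta\ge3\alpha-1,\qquad\gamma\le\tfrac13(1-\sqrt\alpha)^2(1+2\sqrt\alpha)\le\tfrac13(1-\alpha)^2,
\end{equation}
and $\alpha=1$ occurs only on $\QQ$. Hence the sets
\[
\K^+=\{E\le E_Q,\ \alpha\le1\},\qquad\K^-=\{E\le E_Q,\ \alpha>1\}
\]
are invariant under the flow. Solutions in $\K^+$ are global, with $\|\vec u\|_\HH\le\|Q\|_{H^1}$.

\begin{prop}\label{blowup}
If a solution in $\K^-$ exists for all $t\ge0$, then $E=E_Q$ and $\vec u(t)$ converges in $\HH$ to a point of $\QQ$.
\end{prop}
\begin{proof}
We use the convexity argument of \cite{PS}. The function $y=\|u\|_2^2$ satisfies
\[
y''=\|Q\|_{H^1}^2\big(5\gamma+\alpha-E/E_Q\big)>5\|u_t\|_2^2\ge\tfrac54(y')^2/y.
\]
So $y^{-1/4}$ is positive and concave, which forces $y'\le0$ and $\int_0^\infty y''<\infty$. Thus $E=E_Q$ and $\int_0^\infty(\alpha-1)\,dt<\infty$. By \eqref{cone}, $\int_0^\infty\|u_t\|_2\,dt<\infty$, so $u(t)\to u_\infty$ in $L^2$. The convergence holds in $L^3$ along any sequence of times on which $\alpha$ is bounded.

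Taking a sequence with $\alpha\to1$, we get $\beta(u_\infty)=1\ge\alpha(u_\infty)$, so $u_\infty$ is a translate of $Q$. If $\limsup\alpha>1$, there are times $t_n\to\infty$ at which $\alpha$ equals a constant $c>1$. Then $2\beta(u_\infty)\ge3c-1>2$, which is false. Hence $\alpha\to1$ and $\gamma\to0$, and the convergence is strong.
\end{proof}

Along a solution, $-\frac d{dt}\jb{u,u_t}=K_0(\vec u)$, where $K_0:=\|Q\|_{H^1}^2(\alpha-\beta-\gamma)$.

\begin{lem}\label{near}
There is $\delta_0>0$ such that $K_0\gtrsim\delta$ on $\K^+\cap\{\delta\le\delta_0\}$.
\end{lem}
\begin{proof}
By \eqref{GN} and \eqref{cone},
\[
\|(1-\Delta)u-u^2\|_{H^{-1}}^2\le\|Q\|_{H^1}^2(\alpha-2\beta+\alpha^2)\le\|Q\|_{H^1}^2(1-\alpha)^2.
\]
Translate so that $Q$ is a nearest ground state to $u$. Then $h=u-Q$ is $H^1$-orthogonal to $\ker L$, so
\[
\|h\|_{H^1}\lesssim\|Lh\|_{H^{-1}}\lesssim1-\alpha+\|h\|_{H^1}^2.
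\]
With \eqref{cone} this gives $\delta\lesssim1-\alpha$. Finally, for $\alpha$ near $1$,
\[
\alpha-\beta-\gamma\ge\alpha-\alpha^{3/2}-\tfrac13(1-\alpha)^2\gtrsim1-\alpha.\qedhere
\]
\end{proof}

The following proposition is the main step of the paper.

\begin{prop}[Corrected virial estimate]\label{positive}
There are continuous, translation invariant functionals $\Psi,\DD$ on $\HH$ such that every solution satisfies
\begin{equation}\label{identity}
K(u)+\frac d{dt}\Psi(\vec u)=\DD(\vec u).
\end{equation}
On $\K^+$ we have $|\Psi(u,v)|\lesssim\|v\|_2$ and $\DD(u,v)\ge0$, and $\DD(u,v)=0$ only if $u=0$ or $v=0$.
\end{prop}

\subsection{4D and 5D cases}
Take $\Psi=0$ and $\DD=K$. Put $m=\|u\|_2^2/\|Q\|_2^2$ and $g=\|\nabla u\|_2^2/\|\nabla Q\|_2^2$, so that $K$ is a positive multiple of $g-\beta$. Let $(u,v)\in\K^+$ with $u\ne0$, and suppose that $r:=\beta/g\ge1$. Then $g\le\beta\le1$. By the arithmetic-geometric mean inequality and \eqref{GN},
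\[
3\alpha-2g=\tfrac{6-d}2m+\tfrac{d-4}2g\ge m^{\frac{6-d}2}g^{\frac{d-4}2}\ge r^2.
\]
Thus $1\ge E/E_Q\ge1+3\gamma+(r-1)(r+1-2g)$. This forces $r=1$ and $v=0$, as required.

In 4D we also have $E/E_Q\ge m+2g(1-\sqrt m)$. When $E<E_Q$, it follows that either $m,g<1$ or $m,g>1$. This is the equivalence of the $L^2$ and $H^1$ conditions, which is also proved in \cite{GS}.

\subsection{3D case}
Let $A=1-\Delta$ and $B=1-2\Delta$. For $(u,v)\in\HH$ put
\[
w=B^{-1}v,\quad f=u^2,\quad\rho=u-B^{-1}u,\quad X=f+\tfrac12\Delta u,\quad Y=Au-f,
\]
and let $\TT(h)=\jb{Bh,w^2}+2\int h|\nabla w|^2$ for $h\in H^1$. We define
\begin{equation}\label{Psi}
\Psi=\int\frac14\nabla u\cdot\nabla w-\frac12u^2w-\frac13w^3-2w|\nabla w|^2\,dx
\end{equation}
and $\DD=\DD_0+\DD_1$, where
\[
\DD_0=K(u)+\tfrac12\jb{X,B^{-1}Y},\qquad\DD_1=\tfrac14\jb{\nabla w,B\nabla w}-\int\rho|\nabla w|^2-\TT(B^{-1}f).
\]
Since $\|w\|_{H^2}\sim\|v\|_2$, continuity and the bound on $\Psi$ follow from the Sobolev inequality.

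\begin{lem}[Normal form identity]
The identity \eqref{identity} holds.
\end{lem}
\begin{proof}
We have $u_t=Bw$ and $w_t=-B^{-1}Y$, with $w\in C_tH^2\cap C^1_tH^1$. The time derivative of the first two terms of \eqref{Psi} is
\[
\tfrac14\jb{\nabla w,B\nabla w}+\tfrac12\jb{X,B^{-1}Y}-\int uwBw.
\]
That of the last two is $-\TT(w_t)=\TT(B^{-1}Au)-\TT(B^{-1}f)$. Integration by parts and the relation $2B^{-1}A=1+B^{-1}$ give
\[
\int uwBw=\jb{Au,w^2}+2\int u|\nabla w|^2=\TT(B^{-1}Au)+\int\rho|\nabla w|^2.
\]
Adding these formulas proves the lemma.
\end{proof}

Let $M=\|Q\|_2^2=\|\nabla Q\|_2^2$. We need a bound for $M$ and one more sharp inequality. For the test function $\operatorname{sech}^2|x|$, the integrals of $u^2$, $u^3$, $|\nabla u|^2$ are $4\pi J_2$, $4\pi J_3$, $16\pi(J_2-J_3)$, where
\[
J_2=\frac{\pi^2-6}{18}=0.21497\ldots,\qquad J_3=\frac45J_2-\frac1{15}=0.10531\ldots.
\]
Hence \eqref{GN} gives $M\le16\pi\big(4J_2(J_2-J_3)\big)^{3/2}J_3^{-2}<132$. By Del Pino and Dolbeault \cite[Theorem 1]{DD}, the quotient $\|u\|_4^4/(\|\nabla u\|_2^2\|u\|_3^2)$ on $\R^3$ is maximized by $(1+|x|^2)^{-1}$. Evaluating it there, we get
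\begin{equation}\label{DPD}
\|u\|_4^4\le\tfrac14(4/\pi^2)^{2/3}\|\nabla u\|_2^2\|u\|_3^2.
\end{equation}

\emph{In the rest of this subsection, all integrals, norms and pairings are taken with respect to $M^{-1}dx$.} This only divides $\DD$ by $M$. Put $\nu(h)=(\|h\|_2\|\nabla h\|_2)^{1/2}$. By H\"older's inequality, \eqref{GN} and duality,
\begin{equation}\label{tri}
\int|h_1h_2h_3|\le2\nu(h_1)\nu(h_2)\nu(h_3),\qquad\jb{h^2,(b^2-\Delta)^{-1}h^2}\le\frac2b\nu(h)^4\quad(b>0).
\end{equation}
In particular $\jb{h^2,B^{-1}h^2}\le\sqrt2\,\nu(h)^4$.

If $u=0$ then $\DD\ge0$, so we assume $u\ne0$ and write
\[
m=\|u\|_2^2,\quad g=\|\nabla u\|_2^2,\quad p=\int u^3,\quad\theta=\|v\|_2^2,\quad k=\frac gm,\quad n=(mg)^{1/4}.
\]
Then $K=g-p/2$ and $\kappa:=2n^3-p\ge0$. Since $(132/\pi^2)^{2/3}<4\sqrt2$, \eqref{DPD} yields
\begin{equation}\label{L4}
\|f\|_2^2\le(M/\pi^2)^{2/3}gn^2\le4\sqrt2\,gn^2.
\end{equation}
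The condition $E\le E_Q$ becomes
\begin{equation}\label{theta}
\theta+\tfrac23\kappa\le\Theta(m,g):=\tfrac23-m-g+\tfrac43(mg)^{3/4}.
\end{equation}
The function $\Theta$ is strictly increasing in $g$ for $g<m^3$, strictly decreasing for $g>m^3$, and non-positive on the line $m+g=2$. So when $E\le E_Q$, the conditions $m+g\le2$ and $m\le1$ are equivalent, and $m=1$ forces $E=E_Q$. This gives the equivalence of the $L^2$ and $H^1$ conditions in 3D. By Young's inequality,
\begin{equation}\label{young}
\Theta\le\frac23-m+\frac{m^3}{3\lambda^3}+(\lambda-1)km\qquad(\lambda>0).
\end{equation}
Finally, $\nu(\rho)^2\le\frac12\|\rho\|_{H^1}^2$ and $4|\xi|^2(1+|\xi|^2)\le(1+2|\xi|^2)^2$, so
\begin{equation}\label{rho}
\nu(\rho)^2\le g/2.
\end{equation}

From now on $(u,v)\in\K^+$. We set
\[
\varphi=0.52+1.1\sqrt m\le1.62,\qquad\mu=\varphi g.
\]

\begin{lem}[Velocity terms]\label{velocity}
$\DD_1\ge-\mu\theta$.
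\end{lem}
\begin{proof}
Put $\tilde m=\jb{w,Bw}$ and $\tilde g=\jb{\nabla w,B\nabla w}=\|\nabla w\|_2^2+2\|\Delta w\|_2^2$. Then $\theta=\tilde m+2\tilde g$. By \eqref{tri} and \eqref{rho},
\[
\int\rho|\nabla w|^2\le2\nu(\rho)\|\nabla w\|_2\|\Delta w\|_2\le\tfrac12\sqrt g\,\tilde g.
\]

As a trilinear form in $(h,w,w)$, $\TT$ has symbol $1+x_1+x_2+x_3$, where $x_j=|\xi_j|^2$ and $\xi_1+\xi_2+\xi_3=0$. Since
\[
4\sum_{i<j}x_ix_j-\Big(\sum_jx_j\Big)^2=4\big(x_1x_2-(\xi_1\cdot\xi_2)^2\big)\ge0,
\]
this symbol is at most $\prod_j(1+2x_j)^{1/2}$. Let $\tilde w$ be the real function with Fourier transform $(1+2|\xi|^2)^{1/2}|\hat w|$, so that $\nu(\tilde w)^4=\tilde m\tilde g$. Plancherel's theorem, \eqref{tri} and \eqref{L4} give
\[
|\TT(B^{-1}f)|\le\|f\|_2\|B^{-1/2}(\tilde w^2)\|_2\le2\sqrt{2gn^2\tilde m\tilde g}.
\]
Therefore
\[
\DD_1+\mu\theta\ge\mu\tilde m+\big(2\mu+\tfrac14-\tfrac12\sqrt g\big)\tilde g-2\sqrt{2gn^2\tilde m\tilde g},
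\]
and it is enough to show that $\varphi(2\mu+\frac14-\frac12\sqrt g)\ge2\sqrt{mg}$. As $2\mu+\frac14\ge\sqrt{2\varphi g}$, this follows from $\sqrt2\varphi^{3/2}-\varphi/2\ge2\sqrt m$. The tangent line bound $\varphi^{3/2}\ge1.65\varphi-0.6655$ at $\varphi=1.21$ gives
\[
\sqrt2\varphi^{3/2}-\varphi/2\ge1.83\varphi-0.95\ge2\sqrt m.\qedhere
\]
\end{proof}

\begin{lem}[Away from the ground state]\label{away}
If $m\le8/9$, then $\DD_0>\mu\theta$.
\end{lem}
\begin{proof}
Expanding the definition,
\[
\DD_0=\tfrac78g-\tfrac18\jb{\nabla u,B^{-1}\nabla u}-\tfrac18\jb{f,\rho}-\tfrac12\jb{f,B^{-1}f}.
\]
Jensen's inequality gives $\jb{\nabla u,B^{-1}\nabla u}\le g/(1+2k)$. With \eqref{tri} and \eqref{rho} we obtain
\begin{equation}\label{crude}
\frac{\DD_0-\mu\theta}g\ge\frac34+\frac k{4(1+2k)}-\frac{\sqrt m}{4\sqrt2}-\frac m{\sqrt2}-\varphi\Theta.
\end{equation}
Put $z=\sqrt m\in[0,0.943]$. Then
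\[
\frac34-\frac z{4\sqrt2}-\frac{z^2}{\sqrt2}-\varphi\Big(\frac23-z^2+0.265z^6\Big)\ge F(z),
\]
where
\[
F(z)=0.403-0.911z-0.188z^2+1.1z^3-0.138z^6-0.292z^7.
\]

We claim that $F>0.007$ on $[0,0.943]$. Direct evaluation gives
\begin{gather*}
F(0)=0.403,\qquad F(0.943)>0.008,\\
F(0.655)>0.0087,\qquad-0.003<F'(0.655)<0,\qquad F''(0.655)>0.
\end{gather*}
Since $F''$ is concave, the set where $F''\ge0$ is an interval containing $0.655$. On it $F$ lies above its tangent at $0.655$, hence above $0.0078$. On each remaining interval $F$ is concave, so its minimum is attained at an endpoint. This proves the claim.

If $k\le3/5$, use \eqref{young} with $\lambda=1.08$, for which $1/(3\lambda^3)<0.265$. We have $\varphi<1.558$, so
\[
0.08\,\varphi km\le0.111k\le\frac k{4(1+2k)}.
\]
Hence \eqref{crude} is at least $F(z)>0$. If $k\ge3/5$, use \eqref{young} with $\lambda=1$. Then \eqref{crude} is at least
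\[
F(z)+\tfrac3{44}-\varphi\big(\tfrac13-0.265\big)m^3>0.007+0.068-0.075=0.\qedhere
\]
\end{proof}

The bound \eqref{crude} is negative at $Q$, where $\DD_0=0$. Near $Q$ we use instead that $u$ almost attains equality in \eqref{GN}.

\begin{lem}[Near the ground state]\label{close}
If $m\ge8/9$ and $(u,v)\notin\QQ$, then $\DD_0>\mu\theta$.
\end{lem}
\begin{proof}
First, $k>1/2$. Otherwise \eqref{young} with $\lambda=9/8$ gives
\[
0\le\Theta\le\tfrac23-\tfrac{15}{16}m+\tfrac13(8m/9)^3,
\]
but this convex function is negative at $m=8/9$ and at $m=1$. Also $k\le5/4$, since $m+g\le2$. Put
\[
r=\sqrt k,\qquad a=1-n,\qquad s=1-r.
\]
Then $m=n^2/r$, $g=n^2r$ and $\sqrt{8r/9}\le n\le\sqrt r$. Moreover $0<a<0.21$, since $n=1$ occurs only on $\QQ$. In these variables
\begin{equation}\label{theta2}
\Theta=2a^2-\tfrac43a^3-n^2s^2/r.
\end{equation}

\emph{Step 1: an orthogonal decomposition.} Equip $H^{-1}$ with the inner product $(h,h')_*=\jb{h,B^{-1}h'}$, and let $\Pi$ be the orthogonal projection onto the complement of $Bu$. Then
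\[
\DD_0=G(p)+\tfrac12(\Pi X,\Pi Y)_*,\qquad G(p)=g-\frac p2+\frac{(p-g/2)(m+g-p)}{2(m+2g)}.
\]
The energy bound gives $2p\ge3(m+g)-2\ge m+\frac32g$. Hence $G'\le-\frac12$ on $[p,2n^3]$, and $G(p)\ge G(2n^3)+\kappa/2$. Furthermore,
\[
\frac{G(2n^3)}{n^2}=a-s+\frac{(4n-r)(2ar+s^2)}{4(1+2r^2)}\ge1.42a-s.
\]
Indeed, the inequality follows from $4n-r\ge0.84(2r+1/r)$, and thus from
\[
3.77\sqrt r\ge2.68r+0.84/r.
\]
The latter holds at $r^2=1/2$ and at $r^2=5/4$, and in between by concavity.

\emph{Step 2: the orthogonal part.} Let
\[
b=\min(r,1),\qquad e=f-\frac nb(b^2-\Delta)u,\qquad\omega=n\Big(2b-\frac1b\Big)\in[0,1).
\]
Since $b^2\ge1/2$, we have $B^{-1}\le b^2(b^2-\Delta)^{-1}$. Expanding the square and using \eqref{tri}, we find
\begin{equation}\label{e}
\|e\|_*^2\le b^2\Big(\frac{2n^4}b-\frac{2np}b+\frac{n^2}{b^2}(b^2m+g)\Big)=2nb\kappa+\frac{n^4(r-b)^2}r.
\end{equation}
From $\Pi\Delta u=\frac12\Pi u$ we get
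\[
\Pi X=\Pi f+\tfrac14\Pi u,\qquad\Pi Y=\tfrac12\Pi u-\Pi f,\qquad\Pi e=\Pi f-\tfrac\omega2\Pi u.
\]
So $(1-\omega)\Pi X-(\omega+\frac12)\Pi Y=\frac32\Pi e$. The inequality $\|h-h'\|_*^2\ge-4(h,h')_*$ and Step 1 now give
\begin{equation}\label{refined}
\DD_0\ge n^2(1.42a-s)+\frac\kappa2-\frac{9\|e\|_*^2}{16(1-\omega)(1+2\omega)}.
\end{equation}

\emph{Step 3: the case $r\le1$.} Here $1-\omega=a+ns(2+1/r)\ge a+s$. Also $nr/(1+2\omega)\le2/3$. Indeed, this is equivalent to $n(4/r-5r)\le2$, which follows from $n\le\sqrt r$ and $r^2\ge1/2$. By \eqref{e}, the term subtracted in \eqref{refined} is at most
\[
\frac{3nr\kappa}8\Big(\frac1{1-\omega}+\frac2{1+2\omega}\Big)\le\frac{3nr\kappa}{8(a+s)}+\frac\kappa2.
\]
Hence, by \eqref{theta},
\[
\DD_0-\mu\theta\ge n^2(1.42a-s)-\mu_*\Theta,\qquad\mu_*=\max\Big\{\frac{9nr}{16(a+s)},\ \mu\Big\}.
\]
In \eqref{theta2} we use $n^2/r\ge2n-r=1-2a+s$ and $s^2(2a-s)\le\frac{32}{27}a^3$. This gives $0\le\Theta\le2a^2-s^2$, and in particular $s\le\sqrt2a$. Finally $\mu_*(\sqrt2a+s)\le n^2$, because $\frac{9\sqrt2}{16}r\le n$ and $1.62\cdot2\sqrt2\cdot0.21<1$. We conclude that
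\[
\DD_0-\mu\theta\ge n^2(1.42-\sqrt2)a>0.
\]

\emph{Step 4: the case $r\ge1$.} Now $\omega=n$, $s\le0$, $n^2\ge8/9$ and $a<1/16$. By \eqref{e}, \eqref{theta} and \eqref{theta2},
\[
\|e\|_*^2\le3n\big(\tfrac23\kappa+n^2s^2/r\big)\le3n(2a^2-\theta).
\]
Since $3n\le1+2n$ and $\mu<2<9/(16a)$, \eqref{refined} yields
\[
\DD_0-\mu\theta\ge1.26a-\frac9{16a}(2a^2-\theta)-\mu\theta\ge\Big(1.26-\frac98\Big)a>0.\qedhere
\]
\end{proof}

On $\QQ$ we have $v=0$ and $\DD=0$. So Lemmas \ref{velocity}, \ref{away} and \ref{close} complete the proof of Proposition \ref{positive}.

\subsection{Localized virial estimate}
We return to Lebesgue measure and to $d=3,4,5$.

\begin{prop}[Rigidity]\label{rigid}
Let $u\ne0$ be a solution in $\K^+$ with $P(\vec u)=0$. Suppose that $\{\vec u(t,\cdot+y(t)):t\ge0\}$ is precompact in $\HH$ for some function $y(t)$. Then $\vec u(t)$ converges in $\HH$ to a point of $\QQ$ as $t\to\infty$.
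\end{prop}
\begin{proof}
Write $\delta(t)=\delta(\vec u(t))$, which is bounded and dominates $\|u_t\|_2$. We first find $c,c_1>0$ such that
\begin{equation}\label{unit}
\int_s^{s+1}(\DD+c_1K_0)\,dt\ge c\int_s^{s+1}\delta\,dt\qquad(s\ge0).
\end{equation}
If $\delta\le\delta_0$ on $[s,s+1]$, this follows from $\DD\ge0$ and Lemma \ref{near}. For the other intervals, it suffices to bound $\int_s^{s+1}\DD$ below by a positive constant and then take $c_1$ small.

If there were no such bound, compactness would produce a nonzero solution in $\K^+\setminus\QQ$ with $\DD=0$ on $[0,1]$. By Proposition \ref{positive}, it is stationary on any subinterval where it does not vanish. A nonzero stationary solution has $\alpha=\beta\le\alpha^{3/2}$, so $\alpha=1$ and it lies in $\QQ$. This contradiction proves \eqref{unit}.

Translate so that $y(0)=0$. Given $\ep\in(0,1)$, choose $R_0\ge1$ such that on $\Omega=\{|x-y(t)|\ge R_0\}$ we have
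\[
\|u(t)\|_{H^1(\Omega)}+\|u(t)\|_{L^3(\Omega)}+\|u_t(t)\|_{L^2(\Omega)}\le\ep\qquad(t\ge0).
\]
Since $\|\vec u(t)\|_\HH$ is bounded below, $y$ is locally bounded. For an integer $T\ge1$ put
\[
R=R_0+\sup_{[0,T]}|y|,\qquad I=\int_0^T\delta\,dt.
\]
Let $\chi$ be a smooth cutoff equal to $1$ on the unit ball, and set $h=x\chi(x/R)$ and $\psi=\frac d2\chi(x/R)$. The constants below do not depend on $\ep$ or $T$.

Let $e$ be the energy density and $W(t)=\int he\,dx$. Since $\partial_te=\operatorname{div}(u_t\nabla u)$ and $P=0$, on $[0,T]$ we have
\[
|W'|\lesssim\ep\delta,\qquad|W-Ey(t)|\lesssim R_0+\ep^2R.
\]
As $E>0$, for small $\ep$ it follows that
\begin{equation}\label{center}
R\lesssim R_0+\ep I.
\end{equation}

Next let $V=-\int u_t(h\cdot\nabla u+\psi u)\,dx$, so that $|V|\lesssim R$. Then
\begin{align*}
V'={}&\int\sum_{j,l}\partial_lh_j\,\partial_ju\,\partial_lu+u\nabla\psi\cdot\nabla u+\big(\tfrac13\operatorname{div}h-\psi\big)u^3\,dx\\
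&+\int\big(\psi-\tfrac12\operatorname{div}h\big)\big(|\nabla u|^2+u^2-u_t^2\big)\,dx=K(u)+\mathrm{Err}(\vec u).
\end{align*}
Here $\mathrm{Err}$ is an integral over $|x|\ge R$ of quadratic and cubic terms with bounded coefficients. It vanishes on $\QQ$, because both $V'$ and $K$ do. Comparing $\vec u$ with a nearest point of $\QQ$, we get
\[
|\mathrm{Err}|\lesssim\min\{\ep^2,(\ep+\delta)\delta\}\lesssim\ep\delta.
\]
By \eqref{identity}, \eqref{unit} and \eqref{center},
\[
cI\le\Big[V+\Psi-c_1\jb{u,u_t}\Big]_0^T+C\ep I\le CR_0+C\ep I.
\]

Fixing $\ep$ small and letting $T\to\infty$, we obtain $\int_0^\infty\delta\,dt<\infty$. By \eqref{center}, $y$ is bounded, so the forward orbit itself is precompact. Since $\int_0^\infty\|u_t\|_2\,dt<\infty$, $u(t)$ converges in $L^2$ and hence in $H^1$. As $\delta\to0$ along a sequence, the limit is a translate of $Q$ and $E=E_Q$. Conservation of energy then gives $u_t\to0$ in $L^2$.
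\end{proof}

\section{Large data scattering}\label{sec-large}

Let $\A$ be the set of solutions with values in $\K^+$. We say that $u_n\rightharpoonup u$ if $\vec u_n(t)\rightharpoonup\vec u(t)$ weakly in $\HH$ for every $t$.

\begin{lem}\label{weak}
Every sequence in $\A$ has a subsequence with $u_n\rightharpoonup u\in\A$ and $E(u)\le\liminf E(u_n)$. If moreover $E(u_n)\to E(u)$, then $\vec u_n(0)\to\vec u(0)$ in $\HH$.
\end{lem}
\begin{proof}
By the Arzel\`a-Ascoli and Rellich theorems, a subsequence converges to a solution in $L^\infty_t\HH$. By uniqueness, it is the strong solution with the limiting data. For $\vec r_n=\vec u_n(0)-\vec u(0)$ we have
\[
\alpha(u(0))+\alpha(r_n)\le1+o(1),\qquad E(u_n)=E(u)+E(\vec r_n)+o(1).
\]
By \eqref{abc}, $E(\vec r_n)\ge\frac16\|\vec r_n\|_\HH^2-o(1)$, and all the assertions follow.
\end{proof}

\subsection{An \texorpdfstring{$L^3$}{L3} criterion for scattering}
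Let $\phi$ be a free wave with Schwartz data of bounded frequency. For $u\in\A$, the dispersive estimate gives
\[
\Big|\frac d{dt}\big(\vec u(t),\vec\phi(t)\big)_\HH\Big|=\Big|\int u^2\phi_t\,dx\Big|\le C_\phi\jb t^{-3/2}.
\]
Thus $S(-t)\vec u(t)$ has weak limits $\vec u_\pm$ as $t\to\pm\infty$, and, uniformly in $u\in\A$,
\begin{equation}\label{rate}
\big|\big(S(-t)\vec u(t)-\vec u_\pm,\vec\phi(0)\big)_\HH\big|\le C_\phi\jb t^{-1/2}\qquad(\pm t\ge0).
\end{equation}

\begin{prop}\label{criterion}
There is $\eta>0$ such that, for $u\in\A$, the following are equivalent:
\begin{enumerate}
\item[(i)] $u$ scatters as $t\to\infty$;
\item[(ii)] $u\in L^q([0,\infty)\times\R^d)$;
\item[(iii)] $\limsup_{t\to\infty}\|u(t)\|_3\le\eta$.
\end{enumerate}
\end{prop}
\begin{proof}
Free waves decay in $L^3$, so (i) implies (iii). Since $u$ is Lipschitz in $L^2$ and bounded in $H^1$, it is uniformly continuous in $L^q$. So (ii) implies $\|u(t)\|_q\to0$, and hence (iii).

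Assume (iii), and take $T$ so large that $\|u(s)\|_3\le2\eta$ for $s\ge T$. Write $S(t-T)\vec u(T)=S(t)\vec u_++\vec r(t)$. Then $r$ is a free wave with $\|\vec r\|_\HH\lesssim1$, and for every $t\in\R$,
\[
P_{\le k}r(t)=-\int_T^\infty\frac{\sin\big((t-s)\sqrt{1-\Delta}\big)}{\sqrt{1-\Delta}}P_{\le k}\big(u(s)^2\big)\,ds.
\]
By the dispersive estimate and Bernstein's inequality,
\[
\|P_{\le k}r(t)\|_\infty\le C_k\int_\R\min\big\{\jb{t-s}^{-3/2},\eta^2\big\}\,ds\le C_k\eta^{2/3}.
\]
Choose $k$ large and then $\eta$ small, both independently of $u$. Then \eqref{weak-small} gives $\|r\|_Z\le\eta_0/2$. For large $T$, the free wave with data $\vec u_+$ also has $Z_T$ norm at most $\eta_0/2$, by Lemma \ref{free}. Proposition \ref{small} gives (i) and (ii).
\end{proof}

\subsection{Non-radiating solutions}
Define
\[
\NN=\{u\in\A:\vec u_+=\vec u_-=0\},\qquad E_c=\inf\{E(u):u\in\NN,\ u\ne0\}.
\]
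Since $Q\in\NN$, we have $E_c\le E_Q$. A nonzero element of $\NN$ does not scatter in either direction, as otherwise its energy would be zero.

By \eqref{rate}, the maps $u\mapsto\vec u_\pm$ are weakly continuous. The translate $u(\cdot+s,\cdot+y)$ has weak limits $S(s)\vec u_\pm(\cdot+y)$, and these tend weakly to zero as $s\to\infty$, uniformly in $y$. Consequently $\NN$ is translation invariant and closed under weak limits, and
\begin{equation}\label{limit}
u\in\A,\quad s_n\to\infty,\quad u(\cdot+s_n,\cdot+y_n)\rightharpoonup U\quad\Longrightarrow\quad U\in\NN.
\end{equation}
We also use Lions' lemma \cite{L}: a bounded sequence in $H^1$ that does not tend to zero in $L^3$ has a nonzero weak limit, after translations and passage to a subsequence.

\begin{lem}\label{minimal}
The infimum $E_c$ is attained. Every $u\in\A$ with $E(u)<E_c$ scatters in both directions.
\end{lem}
\begin{proof}
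By Proposition \ref{criterion}, each member of a minimizing sequence can be translated in time so that $\|u_n(0)\|_3\ge\eta$. Lions' lemma and Lemma \ref{weak} give a nonzero limit in $\NN$ with energy at most $E_c$. If $u\in\A$ does not scatter forward, the same argument and \eqref{limit} give a nonzero $U\in\NN$ with $E(U)\le E(u)$, so $E(u)\ge E_c$. The backward direction follows by time reversal.
\end{proof}

\begin{prop}\label{compact}
Suppose that $u\in\A$ has energy $E_c$ and does not scatter as $t\to\infty$. Then $u$ satisfies the hypotheses of Proposition \ref{rigid}.
\end{prop}
\begin{proof}
Let $t_n\to\infty$, and let $s_n\ge t_n$ be the first time at which $\|u(s_n)\|_3\ge\eta$. It exists by Proposition \ref{criterion}. Along a subsequence and for suitable $y_n$,
\[
u(\cdot+s_n,\cdot+y_n)\rightharpoonup U\in\NN\setminus\{0\}.
\]
Since $E(U)\ge E_c$, Lemma \ref{weak} shows that the convergence is strong at time $0$. If $s_n-t_n$ were unbounded, we would have $\|U(t)\|_3\le\eta$ for all $t<0$, and $U$ would scatter backward. This is impossible. So we may assume $s_n-t_n\to s_*<\infty$, and then $\vec u(t_n,\cdot+y_n)\to\vec U(-s_*)$ by continuity of the flow.

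The forward orbit is therefore precompact modulo translations, and it stays away from zero. It follows that at each time some ball of fixed radius carries a fixed amount of the $\HH$ norm. Taking its center as $y(t)$ gives the required precompactness.

Suppose now that $P\ne0$. Choose a Lorentz boost $\Gamma$ along $P$, with small rapidity $\sigma>0$, such that
\[
E':=E_c\cosh\sigma-|P|\sinh\sigma<E_c.
\]
Approximate $\vec u(0)$ by $C_c^\infty$ data with $E<E_Q$ and $\alpha<1$. This is possible because $\lambda\vec u(0)$ satisfies both strict inequalities for $0<\lambda<1$. The corresponding solutions $u_n$ are smooth, global and supported in sets $\{|x|\le|t|+C_n\}$. They converge to $u$ in $\HH$, locally uniformly in time.

Each $u_n\circ\Gamma$ is a global smooth solution with compact support at every time. The divergence theorem for the energy-momentum tensor gives $E(u_n\circ\Gamma)\to E'<E_Q$, for the appropriate orientation of the boost. By Proposition \ref{blowup}, $u_n\circ\Gamma\in\A$ for large $n$. Lemma \ref{weak} then shows that $u\circ\Gamma\in\A$, with energy at most $E'$. By Lemma \ref{minimal} and Proposition \ref{criterion}, $u\circ\Gamma\in L^q(\R^{1+d})$. This norm is Lorentz invariant, so $u$ scatters, a contradiction. Hence $P=0$.
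\end{proof}

\subsection{Proof of Theorems \ref{thm-below} and \ref{thm-at}}
Part (a) of both theorems follows from Proposition \ref{blowup} and time reversal.

Apply Propositions \ref{compact} and \ref{rigid} to the minimizer given by Lemma \ref{minimal}. It converges to a point of $\QQ$, so $E_c=E_Q$. Theorem \ref{thm-below}(b) now follows from Lemma \ref{minimal} and Proposition \ref{criterion}. The formulation with $L^2$ norms was shown to be equivalent in Section \ref{sec-var}.

Finally, let $u\in\A$ have energy $E_Q=E_c$. If it does not scatter in a given time direction, Propositions \ref{compact} and \ref{rigid} show that it converges to a point of $\QQ$ in that direction. This is Theorem \ref{thm-at}(b).\qed

\begin{thebibliography}{99}

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai. Spectra of linearized operators for NLS solitary waves. {\em SIAM J. Math. Anal.}, 39:1070--1111, 2007.

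\bibitem{CGM} X. Cheng, Z. Guo, and S. Masaki. Scattering for the mass-critical nonlinear Klein-Gordon equations in three and higher dimensions. arXiv:2003.01468.

\bibitem{DD} M. Del Pino and J. Dolbeault. Best constants for Gagliardo-Nirenberg inequalities and applications to nonlinear diffusions. {\em J. Math. Pures Appl.}, 81:847--875, 2002.

\bibitem{DM} T. Duyckaerts and F. Merle. Dynamics of threshold solutions for energy-critical wave equation. {\em Int. Math. Res. Pap.}, 2008, rpn002.

\bibitem{DR} T. Duyckaerts and S. Roudenko. Threshold solutions for the focusing 3D cubic Schr\"odinger equation. {\em Rev. Mat. Iberoam.}, 26:1--56, 2010.

\bibitem{GV} J. Ginibre and G. Velo. The global Cauchy problem for the non linear Klein-Gordon equation. {\em Math. Z.}, 189:487--505, 1985.

\bibitem{GS} Z. Guo and J. Shen. Scattering for the quadratic Klein-Gordon equations. arXiv:1906.01809.

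\bibitem{IMN} S. Ibrahim, N. Masmoudi, and K. Nakanishi. Scattering threshold for the focusing nonlinear Klein-Gordon equation. {\em Anal. PDE}, 4:405--460, 2011.

\bibitem{KM} C. E. Kenig and F. Merle. Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation. {\em Acta Math.}, 201:147--212, 2008.

\bibitem{KRS} C. E. Kenig, A. Ruiz, and C. D. Sogge. Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators. {\em Duke Math. J.}, 55:329--347, 1987.

\bibitem{KSV} R. Killip, B. Stovall, and M. Visan. Scattering for the cubic Klein-Gordon equation in two space dimensions. {\em Trans. Amer. Math. Soc.}, 364:1571--1631, 2012.

\bibitem{Kl} S. Klainerman. Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions. {\em Comm. Pure Appl. Math.}, 38:631--641, 1985.

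\bibitem{KMM} M. Kowalczyk, Y. Martel, and C. Mu\~noz. Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space. {\em J. Amer. Math. Soc.}, 30:769--798, 2017.

\bibitem{Kw} M. K. Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. {\em Arch. Rational Mech. Anal.}, 105:243--266, 1989.

\bibitem{L} P.-L. Lions. The concentration-compactness principle in the calculus of variations. The locally compact case, part 2. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 1:223--283, 1984.

\bibitem{NS} K. Nakanishi and W. Schlag. Global dynamics above the ground state for the nonlinear Klein-Gordon equation without a radial assumption. {\em Arch. Ration. Mech. Anal.}, 203:809--851, 2012.

\bibitem{PS} L. E. Payne and D. H. Sattinger. Saddle points and instability of nonlinear hyperbolic equations. {\em Israel J. Math.}, 22:273--303, 1975.

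\bibitem{Sc} T. Schottdorf. Global existence without decay for quadratic Klein-Gordon equations. arXiv:1209.1518.

\bibitem{Sh} J. Shatah. Normal forms and quadratic nonlinear Klein-Gordon equations. {\em Comm. Pure Appl. Math.}, 38:685--696, 1985.

\bibitem{St} R. S. Strichartz. Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations. {\em Duke Math. J.}, 44:705--714, 1977.

\bibitem{T} T. Tao. A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. {\em Dyn. Partial Differ. Equ.}, 4:1--53, 2007.

\bibitem{W} M. I. Weinstein. Nonlinear Schr\"odinger equations and sharp interpolation estimates. {\em Comm. Math. Phys.}, 87:567--576, 1983.

\end{thebibliography}
\end{document}
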